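\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathcal{P}_{d-1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Higher Order Poincar\'e Inequalities]
{Higher Order Poincar\'e Inequalities\\ for Log-Concave Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that orthogonality to all polynomials of degree at most $d-1$ improves
the Poincar\'e inequality of a log-concave measure, with constants independent
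of the dimension. If the potential has Hessian at least $\kappa$, every
function $f$ lies within $L^2$-distance $(\kappa d)^{-1/2}\|\nabla f\|_2$ of
such a polynomial, and this is sharp for every $d$. We also prove a Jackson-type
theorem for arbitrary log-concave measures. On any convex body $K$ it gives the
error $C\operatorname{diam}(K)\,d^{-1}\|\nabla f\|_2$ with a universal constant
$C$. Versions in $L^p$ yield exponential concentration on the same scales for
Lipschitz functions orthogonal to polynomials.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the fluctuations that remain in a function of many
variables after its polynomial part of degree at most $d-1$ has been removed.
For $d=1$ they are described by Poincar\'e inequalities and by the
concentration of measure phenomenon. We ask how much smaller they become as $d$
grows, for measures which have neither a product structure nor an explicit
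orthogonal basis.

Bobkov, G\"otze and Sambale \cite{BGS} developed higher order concentration in
several settings; see also Adamczak and Wolff \cite{AW}. For product measures,
their higher order Efron--Stein inequality gains from the absence of Hoeffding
terms of low order. Under a logarithmic Sobolev inequality, they bound
functions with centered partial derivatives in terms of the derivatives of
order $d$. For the Gaussian measure, and for homogeneous functions on the
sphere, the centering follows from orthogonality to polynomials. For other
measures the two conditions are different, and polynomials are no longer
eigenfunctions of the natural diffusion operator.

For measures more log-concave than the Gaussian, Cordero-Erausquin, Fradelizi
and Maurey \cite{CFM} gained a factor $2$ in the Poincar\'e inequality by
removing an affine function. E.~Milman \cite{M3} showed that all eigenvalues of
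such a measure dominate the Gaussian ones. His proof uses Caffarelli's
contraction, which does not preserve polynomials.

In approximation theory, the question is that of a Jackson theorem with
dimension-free constants. On the line there is an extensive weighted theory,
surveyed by Lubinsky \cite{Lu}. Product measures can be reached by
tensorization, as in the work of Bizeul and Klartag \cite{BK} on the
exponential distribution. In the uniform norm the constants depend on the
dimension, cf.\ Newman and Shapiro \cite{NS}. This cannot be avoided: the unit
ball of $\R^n$ contains $e^{cn}$ points at mutual distance at least $1$, so
approximating all $1$-Lipschitz functions within $1/4$ requires a degree of
order $n$. We shall see that this obstruction disappears in $L^2$, for all
convex bodies at once.

\subsection{Uniformly log-concave measures}

Let $\mu$ be a probability measure on $\R^n$ with density $e^{-V}$, where
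$V\colon\R^n\to(-\infty,\infty]$. Given $\kappa\ge0$, we call $\mu$
\emph{$\kappa$-log-concave} if $V(x)-\kappa|x|^2/2$ is convex. For $\kappa=0$
this is ordinary log-concavity. We write $\|\cdot\|_p$ for the norm of
$L^p(\mu)$, and $\PP$ for the polynomials of total degree at most $d-1$. Put
$$
\dist_q(f,\PP)=\inf_{Q\in\PP}\|f-Q\|_q,
$$
and write $f\perp\PP$ if $\int fQ\,d\mu=0$ for all $Q\in\PP$. Functions whose
gradient appears in a statement are real-valued and locally Lipschitz in the
interior of the support of $\mu$.

\begin{theorem}\label{uniform}
Let $\mu$ be $\kappa$-log-concave with $\kappa>0$, and let $d\ge1$. For every $f$,
\begin{equation}\label{sharp}
\inf_{Q\in\PP}\int (f-Q)^2\,d\mu\ \le\ \frac1{\kappa d}\int|\nabla f|^2\,d\mu.
\end{equation}
If $2\le p<\infty$, $f\in L^p(\mu)$ and $f\perp\PP$, then
\begin{equation}\label{sharpp}
\|f\|_p\ \le\ \frac{p-1}{\sqrt{\kappa d}}\ \|\nabla f\|_p.
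\end{equation}
\end{theorem}

Equality holds in \eqref{sharp} for a Gaussian measure and a Hermite polynomial
of degree $d$. The case $d=1$ is the Brascamp--Lieb inequality \cite{BL}, and
the case $d=2$ follows from \cite{CFM}. To our knowledge, \eqref{sharp} is new
for $d\ge3$.

For the Gaussian measure, $L^p$-bounds like \eqref{sharpp} belong to the circle
of the heat smoothing conjecture of Mendel and Naor \cite{MN}. Eskenazis and
Ivanisvili \cite{EI} proved them on the line and for holomorphic polynomials.
The Gaussian form of the conjecture was recently disproved for $1<p<2$ in
\cite{Cx}, which is why we assume $p\ge2$. For Gaussian inequalities in the
opposite direction, of Bernstein--Markov type, see \cite{Ko,CCLZ}.

Inequality \eqref{sharpp} gives a higher order concentration bound that
requires only one derivative.

\begin{corollary}\label{conc}
Let $\mu$ be $\kappa$-log-concave with $\kappa>0$. If $|\nabla f|\le1$ and
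$f\perp\PP$, then
$$
\int\exp\Big\{\frac{\sqrt{\kappa d}}{2e}\,|f|\Big\}\,d\mu\le2.
$$
\end{corollary}

\subsection{General log-concave measures}

Our main result needs no lower bound on the curvature. It suffices that
curvature can be created by a convex perturbation of the potential, and this
perturbation may be as large as the degree.

\begin{theorem}\label{general}
Let $\mu$ be log-concave, $d\ge1$ and $\kappa>0$. Suppose that there is a
convex function $\phi$ on the interior of the support of $\mu$ such that
\begin{equation}\label{hyp}
V+\phi-\frac\kappa2\,|x|^2\ \text{ is convex}\qquad\text{and}\qquad\|\phi\|_d\le d.
\end{equation}
Then, with a universal constant $C$, for $1<q\le2$ and every $f$,
\begin{equation}\label{jackson}
\dist_q(f,\PP)\le\frac{C}{\sqrt{(q-1)\,\kappa d}}\ \|\nabla f\|_q.
\end{equation}
If $2\le p<\infty$, $f\in L^p(\mu)$ and $f\perp\PP$, then
\begin{equation}\label{tail}
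\|f\|_p\le\frac{Cp}{\sqrt{\kappa d}}\ \|\nabla f\|_p.
\end{equation}
\end{theorem}

A quadratic $\phi$ is always available. For a random vector $X$ with law $\mu$, put
$$
\delta_d(\mu)=\inf_{x_0\in\R^n,\ m\in\R}\
\Big(\E\,\big|\,|X-x_0|^2-m\big|^d\Big)^{1/(2d)}.
$$
This is at most $(\E|X-x_0|^{2d})^{1/(2d)}$ for any $x_0$, and it is smaller
when $\mu$ is concentrated in a thin shell.

\begin{corollary}\label{all}
For every log-concave measure $\mu$ on $\R^n$, every $d\ge1$ and $1<q\le2$,
\begin{equation}\label{mrs}
\dist_q(f,\PP)\le\frac{C}{\sqrt{q-1}}\ \frac{\delta_d(\mu)}{d}\ \|\nabla f\|_q.
\end{equation}
If $|\nabla f|\le1$ and $f\perp\PP$, then
$\int\exp\{c\,d\,|f|/\delta_d(\mu)\}\,d\mu\le2$. In particular, for every
convex body $K\subset\R^n$,
\begin{equation}\label{body}
\inf_{Q\in\PP}\|f-Q\|_{L^2(K)}\le
C\,\frac{\operatorname{diam}(K)}{d}\ \|\nabla f\|_{L^2(K)}.
\end{equation}
The constants $C,c>0$ are universal.
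\end{corollary}

For $d=1$, \eqref{body} is the inequality of Payne and Weinberger \cite{PW}, up
to the constant. In the same case, \eqref{mrs} contains the bounds on the
Poincar\'e constant due to Kannan, Lov\'asz and Simonovits \cite{KLS} and to
Bobkov \cite{Bo}. On the line, \eqref{mrs} with $q=2$ is optimal up to a
universal factor for every log-concave measure and every $d$
(Proposition~\ref{line}). For the exponential distribution there is therefore
no decay in $d$ at all. So a Poincar\'e inequality alone, even in the sharp
form given by the recent solution of the KLS conjecture (see \cite{BKL}),
cannot yield estimates of this kind.

One natural question remains open here. We do not know whether $\delta_d(\mu)$
may be replaced by the supremum of $\|g-\int g\,d\mu\|_d$ over $1$-Lipschitz
functions $g$. A positive answer would extend Theorem~\ref{uniform}, up to
constants, to all log-concave measures satisfying a logarithmic Sobolev
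inequality.

\subsection{A convexity principle}

The $L^p$-estimates rest on a property of entire functions. Let $\mu$ have
compact support, let $1<q\le2$, and let $p=q/(q-1)$. Denote by $\Xi_t$ a random
vector in $\C^n$, independent of $X$, with density proportional to
$e^{-|\xi|^2/t}$. For an entire function $U$ and a complex-valued
$f\in L^p(\mu)$, put
$$
N_t(U)=\big(\E\,|U(X+\Xi_t)|^q\big)^{1/q},\qquad
\|f\|_{(t)}=\sup\Big\{\Big|\int fU\,d\mu\Big| : N_t(U)\le1\Big\}.
$$

\begin{theorem}\label{convex}
Let $\mu$ be $\kappa$-log-concave with compact support, $\kappa\ge0$, and let
$f\ne0$. Then $\log\|f\|_{(t)}$, $t>0$, is a convex function of
$$
\tau=\frac1\kappa\log(1+\kappa t)\qquad(\tau=t\ \text{ if }\ \kappa=0).
$$
\end{theorem}

Thus a crude estimate for large $t$, where $U$ is very smooth, may be
transferred to small $t$, where it becomes a Poincar\'e-type inequality. For
$q=2$ the convexity is, in another form, the monotonicity of Rayleigh quotients
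under Gaussian convolution found by Klartag and Putterman \cite{KP}. For $q<2$
we follow Berndtsson's approach to the curvature of Bergman spaces \cite{Be},
with the weight $|U|^{q-2}$ used by Berndtsson and P\u aun \cite{BP}. Their
general theorems lose a term proportional to $n$ in this situation, and our
task is to avoid that loss. Comparing the two ends of a convex family of dual
norms is an idea of Berndtsson and Lempert \cite{BLe}.

\subsection{Outline}

Section 2 contains a real-variable proof of \eqref{sharp}.
Theorem~\ref{convex} is proved in Section 3. In Section 4 we use it to complete
the proof of Theorem~\ref{uniform}. Section 5 treats general log-concave
measures, and Section 6 gives examples.

\section{The inequality in $L^2$: Proofs}

In Sections 2--5 we may assume that $\mu$ has compact support and that the
functions to be differentiated are Lipschitz. Indeed, let $\mu^{(j)}$ be the
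normalized restrictions of $\mu$ to convex bodies which increase to the
interior of its support. They are $\kappa$-log-concave if $\mu$ is. If $\mu$
satisfies \eqref{hyp}, then so does $\mu^{(j)}$ for large $j$, with $\phi/2$
and $\kappa/2$.

The approximating polynomials obtained for $\mu^{(j)}$ stay bounded in the
finite-dimensional space $\PP$. Hence \eqref{sharp} and \eqref{jackson} pass to
the limit along a subsequence, by Fatou's lemma. If $f\perp\PP$ with respect to
$\mu$, its orthogonal projections $Q_j$ onto $\PP$ in $L^2(\mu^{(j)})$ tend to
zero. So \eqref{sharpp} and \eqref{tail} follow from their versions for
$f-Q_j$.

Let $\mu$ be $\kappa$-log-concave, $\kappa\ge0$. Let $(B_b)_{b\ge0}$ be a
Brownian motion independent of $X$, and put $Y_b=X+B_b$. Denote the law of
$Y_b$ by $\mu_b=e^{-V_b}dx$, and define
$$
f_b(y)=\E\,(f(X)\,|\,Y_b=y).
$$
Norms of $f_b$ are taken with respect to $\mu_b$. The process $f_b(Y_b)$ is a
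reversed martingale, which converges to $f(X)$ as $b\to0$. Differentiation gives
\begin{equation}\label{tweedie}
\begin{gathered}
\nabla V_b=\frac1b\,\E(B_b\,|\,Y_b),\qquad
\nabla^2V_b=\frac1b\,I-\frac1{b^2}\Cov(X\,|\,Y_b),\\
\nabla f_b=\frac1b\Cov(f(X),X\,|\,Y_b).
\end{gathered}
\end{equation}
The conditional law of $X$ given $Y_b$ is $(\kappa+1/b)$-log-concave. The
Brascamp--Lieb inequality therefore shows that
\begin{equation}\label{curv}
\frac{\kappa}{1+\kappa b}\,I\le\nabla^2V_b\le\frac1b\,I,\qquad
|\nabla f_b(Y_b)|^2\le\E\,\big(|\nabla f(X)|^2\,\big|\,Y_b\big).
\end{equation}
Put $L_b=\Delta-\nabla V_b\cdot\nabla$. The first two formulas below are those
of \cite{KP}.

\begin{lemma}\label{flow}
For Lipschitz functions $f,g$ and $b>0$,
\begin{gather}
\frac d{db}\int f_b\,g_b\,d\mu_b=-\int\nabla f_b\cdot\nabla g_b\,d\mu_b,\label{flow1}\\
\frac d{db}\,\|\nabla f_b\|_2^2\le-\|L_bf_b\|_2^2-
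\frac{\kappa}{1+\kappa b}\,\|\nabla f_b\|_2^2.\label{flow2}
\end{gather}
Moreover, for $p\ge2$,
\begin{equation}\label{flow3}
\|f\|_p^2-\|f_b\|_p^2\le(p-1)\,b\,\|\nabla f\|_p^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $X$ is bounded, the spatial derivatives of $f_b$ are bounded and
$\nabla V_b$ grows linearly, locally uniformly in $b$. This justifies the
integrations by parts. Both $e^{-V_b}$ and $f_be^{-V_b}$ solve the heat
equation. Hence $\mathcal Hf_b=0$, where
$\mathcal H=\partial_b-\frac12\Delta+\nabla V_b\cdot\nabla$, and
$\frac d{db}\int F\,d\mu_b=\int\mathcal HF\,d\mu_b$ for functions $F(b,y)$. Now
\begin{gather*}
\mathcal H(f_bg_b)=-\nabla f_b\cdot\nabla g_b,\qquad
\mathcal H|f_b|^p=-\tfrac{p(p-1)}2\,|f_b|^{p-2}|\nabla f_b|^2,\\
\mathcal H|\nabla f_b|^2=-|\nabla^2f_b|_{\rm HS}^2
-2\,\langle\nabla^2V_b\nabla f_b,\nabla f_b\rangle.
\end{gather*}
The first identity gives \eqref{flow1}. The third gives \eqref{flow2}, by
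\eqref{curv} and Bochner's formula
$$
\|L_bf_b\|_2^2=\int\big(|\nabla^2f_b|_{\rm HS}^2
+\langle\nabla^2V_b\nabla f_b,\nabla f_b\rangle\big)\,d\mu_b.
$$
By the second identity, H\"older's inequality and \eqref{curv}, we have
$\frac d{db}\|f_b\|_p^2\ge-(p-1)\|\nabla f_b\|_p^2\ge-(p-1)\|\nabla f\|_p^2$.
This proves \eqref{flow3}.
\end{proof}

If $h$ is bounded, then $U(x)=\E\,h(x+B_b)$ extends to an entire function, and
\begin{equation}\label{adjoint}
\int f_b\,h\,d\mu_b=\int fU\,d\mu.
\end{equation}
Write $|U^{(k)}|$ for the Hilbert--Schmidt norm of the tensor of $k$-th
derivatives. The $k$-th term of the Hermite expansion of $h(x+B_b)$ has squared
$L^2$-norm $b^k|U^{(k)}(x)|^2/k!$.

\begin{lemma}\label{decay}
If $\kappa>0$, and $f\perp\PP$ is Lipschitz, then
$\|f_b\|_2^2\le(1+\kappa b)^{-d}\,\|f\|_2^2$.
\end{lemma}

\begin{proof}
Let $h$ be bounded with $\|h\|_{L^2(\mu_b)}\le1$. By Parseval's identity,
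$\sum_kb^k|U^{(k)}(x_0)|^2/k!\le1$ at some point $x_0$ of the support of $\mu$.
In \eqref{adjoint} we may subtract from $U$ its Taylor polynomial of degree
$d-1$ at $x_0$. If $D$ is the diameter of the support, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{infty}
\|f_b\|_2^2\le\|f\|_2^2\sum_{k\ge d}\frac{D^{2k}}{k!\,b^k}=O(b^{-d})
\qquad(b\to\infty).
\end{equation}
Assume $f\ne0$ and put $r(b)=\|\nabla f_b\|_2^2/\|f_b\|_2^2$. By \eqref{flow1},
$r=-\frac d{db}\log\|f_b\|_2^2$. Since
$\|\nabla f_b\|_2^2\le\|f_b\|_2\|L_bf_b\|_2$, it follows from \eqref{flow2} that
$r'\le-\kappa r/(1+\kappa b)$. So $(1+\kappa b)\,r(b)$ is non-increasing. If it
were ever smaller than $\kappa d$, then \eqref{infty} would fail. Hence
$r(b)\ge\kappa d/(1+\kappa b)$ for all $b$, and it remains to integrate.
\end{proof}

The last step is close to the use of this flow for $H^{-1}$-norms by Klartag
and Lehec \cite{KL}.

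\begin{proof}[Proof of \eqref{sharp}]
Given $g$, let $f$ be $g$ minus its orthogonal projection onto $\PP$. By
\eqref{flow2} and \eqref{curv},
$$
\int_0^\infty(1+\kappa b)\,\|L_bg_b\|_2^2\,db\le
\limsup_{b\to0}\|\nabla g_b\|_2^2\le\|\nabla g\|_2^2.
$$
Integrating \eqref{flow1} and applying Lemma~\ref{decay}, we get
\begin{align*}
\|f\|_2^2=\int fg\,d\mu&=-\int_0^\infty\!\!\int f_b\,L_bg_b\,d\mu_b\,db\\
&\le\Big(\int_0^\infty\frac{\|f\|_2^2\,db}{(1+\kappa b)^{d+1}}\Big)^{1/2}\|\nabla g\|_2
=\frac{\|f\|_2\,\|\nabla g\|_2}{\sqrt{\kappa d}}.\qedhere
\end{align*}
\end{proof}

\section{The convexity principle: Proofs}

Put $\ell(U)=\int fU\,d\mu$. This functional does not vanish on all
polynomials. The vector $X+\Xi_t$ has density
$$
\rho_t(x+iy)=(\pi t)^{-n/2}\exp\{-V_{t/2}(x)-|y|^2/t\}.
$$
Let $M=\frac t2\nabla^2V_{t/2}(x)$. The complex Hessian of $-\log\rho_t$ is
$\frac1{2t}(I+M)$. By \eqref{curv},
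\begin{equation}\label{M}
0\le M\le I,\qquad(I-M)(I+M)^{-1}\le\frac1{1+\kappa t}\,I.
\end{equation}

To avoid questions of growth at infinity, we work in the ball
$\Omega_R=\{|z|<R\}\subset\C^n$ with $R$ large. Fix a compact interval of
positive values of $t$. In this section, $C,c>0$ may depend on this interval
and on $\mu,f,q$, but not on $R$. Since $X$ is bounded, the derivatives of
$\log\rho_t$ of order at most two in $(t,z)$ are $O(R^C)$ in $\Omega_R$. Define
$$
m_R(t)=\min\Big\{\int_{\Omega_R}|U|^q\rho_t\ :\
U\text{ holomorphic in }\Omega_R,\ \ell(U)=1\Big\}.
$$
By Montel's theorem and Fatou's lemma, the minimum is attained, and $m_R(t)$
increases to $\|f\|_{(t)}^{-q}$ as $R\to\infty$. Each $m_R$ is positive and
continuous, and $m_R\le C$.

Fix $t$ and a minimizer $U$, and write $\rho=\rho_t$, $\Xi=\Xi_t$, $Z=X+\Xi$.
Introduce the tilted expectation
$$
\EE F=\frac1{m_R(t)}\ \E\,\big[F\,|U(Z)|^q\,1_{\{Z\in\Omega_R\}}\big].
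$$
The tilt does not change the conditional law of $\Xi$ given $Z$. Functions on
$\Omega_R$ are evaluated at $Z$. Let $\mathcal G$ be the space of all $g$ such
that $gU$ is holomorphic in $\Omega_R$ and $\EE|g|^2<\infty$. Varying $U$ in
the direction $gU-\ell(gU)U$ shows that
\begin{equation}\label{euler}
\ell(gU)=\EE g\qquad(g\in\mathcal G).
\end{equation}

We use H\"ormander's estimate in the following form \cite{Ho,De}. Let $\Phi$ be
plurisubharmonic in a ball, with complex Hessian at least $\omega$, where
$\omega$ is continuous and positive definite. For every smooth $v$ there is a
holomorphic $W$ with
$\int|v+W|^2e^{-\Phi}\le\int\langle\omega^{-1}\bar\partial v,\bar\partial v\rangle e^{-\Phi}$,
provided the right-hand side is finite.

Take $\Phi=-\log\rho+(2-q)\log|U|+\chi$, where $\chi$ is bounded and convex.
This is where the assumption $q\le2$ is essential. We obtain that whenever $wU$
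is smooth and $\EE|w|^2<\infty$, there is $g\in\mathcal G$ with
\begin{equation}\label{hor}
\EE\,|w+g|^2e^{-\chi}\le
2t\ \EE\,\big\langle(I+M)^{-1}\bar\partial w,\bar\partial w\big\rangle\,e^{-\chi}.
\end{equation}
Here $\bar\partial w$ is computed off the zero set of $U$.

The first lemma shows that the boundary of $\Omega_R$ carries little mass. The
weighted argument is of the type used in \cite{BC}.

\begin{lemma}\label{agmon}
We have $\EE\,e^{c|Z|}\le C$.
\end{lemma}

\begin{proof}
Let $\chi=c\sqrt{1+|z|^2}$ with $2tc^2\le1$, and put $w=e^\chi$, $A=\EE w$. By
\eqref{hor}, there is $g\in\mathcal G$ with $\EE|w+g|^2e^{-\chi}\le A/4$. The
Cauchy--Schwarz inequality gives $|\EE(w+g)|\le A/2$, so $A\le2|\EE g|$.

Let $\Omega'$ be a fixed ball containing a neighbourhood of the support of
$\mu$. By \eqref{euler} and the sub-mean value property,
$$
|\EE g|=|\ell(gU)|\le C\,\big(\EE\,|g|^q1_{\Omega'}\big)^{1/q}\le C\,(1+\sqrt A).
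$$
Hence $A\le C$.
\end{proof}

Next we bound the upper second symmetric derivative of $\log m_R$ with respect
to $\tau$, which we denote by $\overline D{}^2\log m_R$. A dot stands for
$t\,\partial_t$. Thus $\dot\tau=t/(1+\kappa t)$ and
$\ddot\tau/\dot\tau=1/(1+\kappa t)$.

\begin{lemma}\label{second}
For every $g\in\mathcal G$ with $\EE g=0$,
\begin{equation}\label{levi}
\dot\tau^2\,\overline D{}^2\log m_R\le
\EE\Big[|g|^2+2\,\frac{\dot\rho}\rho\,\Re g+\frac{\ddot\rho}\rho\Big]
-\Big(\EE\,\frac{\dot\rho}\rho\Big)^2-\frac1{1+\kappa t}\,\EE\,\frac{\dot\rho}\rho.
\end{equation}
\end{lemma}

\begin{proof}
In this proof we parametrize $\rho$ and $m_R$ by $\tau$, and primes denotederivatives in $\tau$. By \eqref{euler}, $(1+\eta g/q)U$ is admissible for
every $\eta\in\C$. Hence
$$
m_R(\tau+\Re\eta)\le m_R(\tau)\,J(\eta),\qquad
J(\eta)=\EE\Big[\Big|1+\frac{\eta g}q\Big|^q\,\frac{\rho_{\tau+\Re\eta}}{\rho_\tau}\Big].
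$$
For all $\zeta\in\C$ we have $0\le|1+\zeta|^q-1-q\Re\zeta\le|\zeta|^2$. By
dominated convergence,
$$
\Big|1+\frac{\eta g}q\Big|^q=1+\Re(\eta g)+
\frac{|\eta g|^2+(q-2)(\Re\,\eta g)^2}{2q}+o(|\eta|^2)
$$
in the $L^1$-norm of $\EE$. Now take logarithms and add the four inequalities
with $\eta=\pm\varepsilon,\pm i\varepsilon$. This gives
$$
\overline D{}^2\log m_R\le
\EE\Big[|g|^2+2\,\frac{\rho'}\rho\,\Re g+\frac{\rho''}\rho\Big]
-\Big(\EE\,\frac{\rho'}\rho\Big)^2.
$$
It remains to replace $g$ by $g/\dot\tau$ and apply the chain rule.
\end{proof}

The individual terms in \eqref{levi} are of the order of the dimension.
Integration by parts reveals their cancellation. Put
$h=\frac q2\,\partial U/U$, a vector in $\C^n$. In the sense of distributions,
\begin{equation}\label{distr}
\partial_j\bar\partial_k|U|^q=h_j\bar h_k|U|^q,\qquad
\bar\partial_k(g|U|^q)=g\,\bar h_k|U|^q\quad(g\in\mathcal G),
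\end{equation}
and the right-hand sides are locally integrable. To check this, differentiate
$(|U|^2+\varepsilon)^{q/2}$ and $gU\bar U(|U|^2+\varepsilon)^{q/2-1}$, and let
$\varepsilon\to0$. Fatou's lemma gives the local integrability of
$|h|^2|U|^q$, after which dominated convergence applies.

Let $\theta$ be a smooth function with values in $[0,1]$, equal to $1$ on
$\Omega_{R/2}$ and supported in $\Omega_{3R/4}$, whose first and second
derivatives are bounded by $C$. With $\Xi\cdot h=\sum_j\Xi_jh_j$, put
$$
w=\theta(Z)\ \Xi\cdot h(Z).
$$
We write $A\simeq B$ if $|A-B|\le Ce^{-cR}$.

\begin{lemma}\label{parts}
We have
\begin{equation}\label{cacc}
\EE\,|h|^21_{\{|Z|\le3R/4\}}\le R^C,\qquad
\EE\,|h|^21_{\{R/2\le|Z|\le3R/4\}}\simeq0.
\end{equation}
Moreover, if $g\in\mathcal G$ and $\EE|g|^2\le R^C$, then
\begin{equation}\label{three}
\EE\,\frac{\dot\rho}\rho\simeq t\,\EE\,\theta^2|h|^2,\qquad
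\EE\,g\,\frac{\dot\rho}\rho\simeq\EE\,g\bar w,\qquad
\EE\,\frac{\ddot\rho}\rho\simeq\EE|w|^2.
\end{equation}
\end{lemma}

\begin{proof}
Test the identity $\sum_j\partial_j\bar\partial_j|U|^q=|h|^2|U|^q$ against
$\rho$ times a smooth cut-off function. A cut-off supported in $\Omega_R$ gives
the first bound in \eqref{cacc}. One supported in $\{R/4<|z|<R\}$ gives the
second, by Lemma~\ref{agmon}.

Let $F$ be smooth with compact support. By rotation invariance of $\Xi$, the
function $\eta\mapsto\E F(X+e^\eta\Xi)$ equals $\int F\rho_{t'}$ with
$t'=te^{\eta+\bar\eta}$. Differentiating at $\eta=0$, we obtain
$$
\int F\dot\rho=\E\sum_k\bar\Xi_k\,\bar\partial_kF(Z),\qquad
\int F\ddot\rho=\E\sum_{j,k}\Xi_j\bar\Xi_k\,\partial_j\bar\partial_kF(Z).
$$
The heat equation also gives
$\int F\dot\rho=t\int\sum_j\partial_j\bar\partial_jF\,\rho$. By mollification,
each of these identities holds for integrable $F$ with compact support, as long
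as the derivatives appearing in it are integrable.

Apply them to $F=\theta|U|^q$ and $F=\theta g|U|^q$, using \eqref{distr}. The
result is \eqref{three}, up to terms containing $1-\theta$ or a derivative of
$\theta$. All such terms are supported in $\{|Z|\ge R/2\}$. Each has a
coefficient $O(R^C)$, because $|\Xi|\le|Z|+C$. Each is at most linear in $g$,
and involves $h$ only on $\{|Z|\le3R/4\}$. They are therefore $O(e^{-cR})$, by
Lemma~\ref{agmon}, \eqref{cacc} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Let $g\in\mathcal G$ with $\EE g=0$ and $\EE|g|^2\le R^C$. Apply
Lemma~\ref{parts} to $g$ and to the constant $1$. Then Lemma~\ref{second} becomes
\begin{equation}\label{reduced}
\dot\tau^2\,\overline D{}^2\log m_R\le
\EE\,|g+w-\EE w|^2-\frac t{1+\kappa t}\,\EE\,\theta^2|h|^2+Ce^{-cR}.
\end{equation}
By \eqref{tweedie}, the conditional mean of $\Xi$ given $Z=x+iy$ is
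$$
a=\frac t2\,\nabla V_{t/2}(x)+iy,
$$
and $\Xi-a$ is real with conditional covariance $\frac t2(I-M)$. So
$w_0=\EE(w\,|\,Z)=\theta\,a\cdot h$ satisfies
\begin{equation}\label{condvar}
\EE|w-w_0|^2=\frac t2\ \EE\,\theta^2\langle(I-M)h,h\rangle.
\end{equation}
The function $w_0U$ is smooth. Since $\bar\partial_ka_j=-\frac12(I-M)_{jk}$,
$$
\bar\partial w_0=-\frac\theta2\,(I-M)h+(a\cdot h)\,\bar\partial\theta.
$$
By \eqref{hor} with $\chi=0$ and by \eqref{cacc}, there is $g_1\in\mathcal G$
with $\EE|g_1|^2\le R^C$ and
\begin{equation}\label{solve}
\EE|w_0+g_1|^2\le
\frac t2\ \EE\,\theta^2\big\langle(I-M)^2(I+M)^{-1}h,h\big\rangle+Ce^{-cR}.
\end{equation}
Take $g=g_1-\EE g_1$. The first term on the right of \eqref{reduced} is then
the variance of $w+g_1$, so it is at most the sum of \eqref{condvar} and
\eqref{solve}. By \eqref{M},
$$
\frac t2\,\big[(I-M)+(I-M)^2(I+M)^{-1}\big]=t\,(I-M)(I+M)^{-1}\le\frac t{1+\kappa t}\,I.
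$$
Consequently $\overline D{}^2\log m_R\le Ce^{-cR}$ throughout the chosen
interval. A continuous function with non-positive upper second symmetric
derivative is concave. Thus $\log m_R-Ce^{-cR}\tau^2/2$ is concave there.
Letting $R\to\infty$ shows that $-q\log\|f\|_{(t)}$ is concave in $\tau$.
\end{proof}

\section{Uniformly log-concave measures: Proofs}

For an entire function $U$ and $x\in\R^n$, put
$\Theta_t(x)=(\E|U(x+\Xi_t)|^q)^{1/q}$. Then $N_t(U)=\|\Theta_t\|_q$. By
orthogonality of monomials,
\begin{equation}\label{fock}
\E|U(x+\Xi_t)|^2=\sum_{k\ge0}\frac{t^k}{k!}\,|U^{(k)}(x)|^2.
\end{equation}

\begin{lemma}\label{local}
For $x,z\in\R^n$ and $k\ge0$,
\begin{gather}
|U^{(k)}(x)|\le\sqrt{k!}\,(2/t)^{k/2}\,\Theta_t(x),\label{cauchy}\\
\Theta_{t/2}(x)^q\le e^{2|x-z|^2/t}\,\Theta_t(z)^q.\label{shift}
\end{gather}
Moreover, for $f\in L^p(\mu)$ and $t=(q-1)b$,
\begin{equation}\label{sandwich}
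\|f_b\|_p\le\|f\|_{(t)}\le\|f\|_p.
\end{equation}
\end{lemma}

\begin{proof}
Janson's hypercontractive inequality for entire functions
\cite[Theorem 11]{Ja} states that
$(\E|U(x+\Xi_{qt/2})|^2)^{1/2}\le\Theta_t(x)$. Together with \eqref{fock} and
$q\ge1$, this gives \eqref{cauchy}.

For an entire $W$ and $s>0$, a shift of the Gaussian density gives
$$
\E|W(z+\Xi_s)|^q=e^{-|x-z|^2/s}\
\E\,\big|W(x+\Xi_s)\,e^{-2\,\Xi_s\cdot(x-z)/(qs)}\big|^q
\ge e^{-|x-z|^2/s}\,|W(x)|^q.
$$
The last step is the sub-mean value property. Apply this with $s=t/2$ to
$W=U(\cdot+\Xi')$, where $\Xi'$ is an independent copy of $\Xi_{t/2}$.
Averaging over $\Xi'$ yields \eqref{shift}.

Since $|U|\le\Theta_t$ on $\R^n$, the second inequality in \eqref{sandwich}
follows from H\"older's inequality. For the first, let $h$ be bounded and let
$U(x)=\E\,h(x+B_b)$. By \eqref{fock}, $\E|U(x+\Xi_t)|^2$ is the squared
$L^2$-norm of the Hermite expansion of $h(x+B_b)$, with its $k$-th term
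multiplied by $(q-1)^{k/2}$. By Nelson's hypercontractive inequality \cite{Ne},
$$
\Theta_t(x)\le\big(\E|U(x+\Xi_t)|^2\big)^{1/2}\le\big(\E|h(x+B_b)|^q\big)^{1/q}.
$$
Hence $N_t(U)\le\|h\|_{L^q(\mu_b)}$, and \eqref{adjoint} completes the proof.
\end{proof}

When complex-valued functions are approximated, we allow complex coefficients
in $\PP$. By the Hahn--Banach theorem,
\begin{equation}\label{hb}
\dist_q(U,\PP)=\sup\Big\{\Big|\int fU\,d\mu\Big| : f\perp\PP,\ \|f\|_p\le1\Big\}.
\end{equation}

\begin{proposition}\label{entire}
Let $\mu$ be $\kappa$-log-concave with $\kappa>0$. For $f\in L^p(\mu)$ with
$f\perp\PP$, and for every entire function $U$,
$$
\|f\|_{(t)}\le(1+\kappa t)^{-d/2}\,\|f\|_p,\qquad
\dist_q(U,\PP)\le(1+\kappa t)^{-d/2}\,N_t(U).
$$
\end{proposition}

\begin{proof}
By \eqref{hb}, the two statements are equivalent. If $N_t(U)\le1$, then
$\Theta_t(x_0)\le1$ at some point $x_0$ of the support. By \eqref{cauchy}, the
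Taylor polynomial of $U$ at $x_0$ of degree $d-1$ approximates $U$ on the
support with error at most
$$
\sum_{k\ge d}\frac{(2D^2/t)^{k/2}}{\sqrt{k!}}=O(t^{-d/2})\qquad(t\to\infty).
$$
So the function $\log\|f\|_{(t)}+\kappa d\tau/2$ is bounded above as
$\tau\to\infty$. It is convex in $\tau$ by Theorem~\ref{convex}, and hence
non-increasing. By \eqref{sandwich}, its limit as $\tau\to0$ is at most
$\log\|f\|_p$.
\end{proof}

\begin{proof}[Proof of \eqref{sharpp} and Corollary \ref{conc}]
Since $q-1=1/(p-1)$, Proposition~\ref{entire} and \eqref{sandwich} give
$$
\|f_b\|_p^2\le\Big(1+\frac{\kappa b}{p-1}\Big)^{-d}\,\|f\|_p^2.
$$
Insert this in \eqref{flow3}, divide by $b$, and let $b\to0$. We obtain
$\kappa d\,\|f\|_p^2\le(p-1)^2\|\nabla f\|_p^2$, which is \eqref{sharpp}.

If $|\nabla f|\le1$, it follows that $\|f\|_k\le k/\sqrt{\kappa d}$ for all
integers $k\ge1$. Expanding the exponential and using $k!\ge(k/e)^k$, as in
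\cite[Section 2]{BGS}, gives the corollary.
\end{proof}

\section{General log-concave measures: Proofs}

Assume \eqref{hyp}. From now on, $C,c>0$ are universal constants. We shall
compare $\mu$ with a uniformly log-concave measure. The comparison costs a
factor exponential in $d$, which Proposition~\ref{entire} can absorb.
Theorem~\ref{convex}, applied to $\mu$ itself, then leads to the right bound
for first derivatives.

We need three known facts.

\smallskip
(A) If $\nu$ is $\kappa'$-log-concave, then for every Borel set $S$,
$$
\int e^{\kappa'\dist(x,S)^2/4}\,d\nu(x)\le\frac1{\nu(S)}.
$$
This is Maurey's consequence of the Pr\'ekopa--Leindler inequality \cite{Ma}.

\smallskip
(B) If $\mu$ is log-concave, $Q\in\PP$ and $1\le q\le2$, then
$\|Q\|_{2q}\le C_0^d\,\|Q\|_q$ with a universal constant $C_0$. See Carbery and
Wright \cite[Theorem 7]{CW}.

\smallskip
(C) Let $\mu$ be log-concave, $r>0$ and $0<v_0\le1/4$. Suppose that
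$\mu\{\dist(\cdot,S)\ge r\}\le v_0$ whenever $\mu(S)\ge1/2$. Then the
$\mu$-perimeter satisfies
$$
\mu^+(A)\ge\frac cr\,\mu(A)\ \ \text{ if }\mu(A)\le\tfrac12,\qquad
\mu^+(A)\ge\frac{c\log(1/v_0)}r\,\mu(A)\ \ \text{ if }\mu(A)\le v_0.
$$
This is E.~Milman's theorem \cite[Theorem 1.1]{M2} at the volumes $1/4$ and
$v_0$, combined with the concavity of the isoperimetric profile \cite{M1}.

\smallskip
Define $d\nu=\mathcal Z^{-1}e^{-\phi/16}\,d\mu$, where $\mathcal Z$ is the
normalizing constant. Since $V+\phi/16=\frac{15}{16}V+\frac1{16}(V+\phi)$, this
measure is $(\kappa/16)$-log-concave. For $K\ge1$ put $G_K=\{\phi\le Kd\}$.

\begin{lemma}\label{compare}
We have $\mu(G_K^c)\le K^{-d}$, and $\mu\le e^{d+Kd/16}\,\nu$ on $G_K$. If
$\mu(S)\ge1/2$, then
\begin{equation}\label{maurey}
\int e^{\kappa\dist(x,S)^2/64}\,d\nu(x)\le e^{3d}.
\end{equation}
\end{lemma}

\begin{proof}
Markov's inequality gives $\mu\{|\phi|\ge Kd\}\le K^{-d}$. The function
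$F(s)=\mu\{\phi\le s\}$ is log-concave, because $\phi$ is convex. It satisfies
$F(4d)\ge3/4$ and $F(-4d)\le4^{-d}$. So the average slope of $\log F$ on
$[-4d,4d]$ is at least $1/8$, and $F(-s)\le e^{-(s-4d)/8}$ for $s\ge4d$. Therefore
$$
\mathcal Z\le e^{d/4}+\frac1{16}\int_{4d}^\infty e^{s/16}F(-s)\,ds\le2e^{d/4}\le e^d.
$$
This proves the comparison on $G_K$. If $\mu(S)\ge1/2$, then
$\mu(S\cap G_4)\ge1/4$, and so $\nu(S)\ge\frac14e^{-5d/4}\ge e^{-3d}$. Now apply (A).
\end{proof}

For $\mu(S)\ge1/2$ and $r=22\sqrt{d/\kappa}$, the lemma with $K=8$ gives
$$
\mu\{\dist(\cdot,S)\ge r\}\le8^{-d}+e^{9d/2-\kappa r^2/64}\le4^{-d}.
$$
Apply (C) with $v_0=4^{-d}$, and then the co-area formula. For Lipschitz
functions $F$ and $1\le q\le2$ we obtain
\begin{gather}
\Big\|F-\int F\,d\mu\Big\|_q\le C\sqrt{d/\kappa}\ \|\nabla F\|_q,\label{cheeger}\\
\|F\|_q\le\frac{C}{\sqrt{\kappa d}}\ \|\nabla F\|_q
\qquad\text{if }\ \mu\{F\ne0\}\le4^{-d}.\label{fk}
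\end{gather}

\begin{lemma}\label{small}
There is a universal constant $L_0$ with the following property. If
$T\ge L_0/\kappa$, $U$ is entire and $\mu(A)\le1600^{-d}$, then
$\|U1_A\|_q\le10^{-d}N_T(U)$.
\end{lemma}

\begin{proof}
Let $\omega_k(v)$ be the supremum of $\|\,|U^{(k)}|\,1_A\|_q$ over all sets
with $\mu(A)\le v$. Suppose that $400v\le4^{-d}$. Put $F=|U^{(k)}|$, and choose
$s\ge0$ with $\mu\{F>s\}\le400v\le\mu\{F\ge s\}$. Since $\mu$ has no atoms,
$s\,(400v)^{1/q}\le\omega_k(400v)$. Also $|\nabla F|\le|U^{(k+1)}|$. Applying
\eqref{fk} to $(F-s)_+$, we find
$$
\omega_k(v)\le\|(F-s)_+\|_q+s\,v^{1/q}\le
\frac C{\sqrt{\kappa d}}\,\omega_{k+1}(400v)+\frac1{20}\,\omega_k(400v).
$$
Iterate this $d$ times, starting from $k=0$ and $v=1600^{-d}$. By
\eqref{cauchy}, $\omega_k\le(2d/T)^{k/2}N_T(U)$ for $k\le d$. Hence
$$
\omega_0(1600^{-d})\le\Big(\frac1{20}+C\sqrt{\frac2{\kappa T}}\,\Big)^dN_T(U),
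$$
and the claim follows if $L_0$ is large enough.
\end{proof}

\begin{proposition}\label{end}
There is a universal constant $L$ such that, with $T=L/\kappa$, every entire
function $U$ satisfies
$$
\dist_q(U,\PP)\le e^{-d}\,N_T(U).
$$
\end{proposition}

\begin{proof}
Fix a universal $K\ge1600$ with $C_0K^{-1/4}\le1/30$, and write $G=G_K$. Let
$L\ge\max(L_0,128)$, and normalize so that $N_T(U)=1$.

The set $S=\{\Theta_T\le2\}$ has $\mu(S)\ge1/2$. By \eqref{shift} and
\eqref{maurey},
$$
\int\Theta_{T/2}^q\,d\nu\le2^q\int e^{2\dist(x,S)^2/T}\,d\nu(x)\le2^qe^{3d}.
$$
Proposition~\ref{entire}, applied to $\nu$ at time $T/2$, provides $Q\in\PP$ with
$$
\|U-Q\|_{L^q(\nu)}\le2e^{3d}\,(L/32)^{-d/2}.
$$
If $L$ is large enough in terms of $K$, Lemma~\ref{compare} therefore gives
\begin{equation}\label{inside}
\|(U-Q)1_G\|_q\le10^{-d}.
\end{equation}

On the complement, $\|U1_{G^c}\|_q\le10^{-d}$ by Lemma~\ref{small}. By
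H\"older's inequality and (B),
$$
\|Q1_{G^c}\|_q\le\mu(G^c)^{1/(2q)}\,\|Q\|_{2q}\le30^{-d}\,\|Q\|_q.
$$
Since $\|U\|_q\le1$, \eqref{inside} gives $\|Q1_G\|_q\le1.1$, and then
$\|Q\|_q\le2$. Hence $\|Q1_{G^c}\|_q\le10^{-d}$. Altogether,
$\|U-Q\|_q\le3\cdot10^{-d}\le e^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $p$ and $q$ be conjugate, and let $f\perp\PP$ with $\|f\|_p=1$. By
Proposition~\ref{end}, $\|f\|_{(T)}\le e^{-d}$, while $\|f\|_{(t)}\le1$ for all
$t>0$. Apply Theorem~\ref{convex} to $\mu$ with curvature parameter $0$. It
gives $\|f\|_{(t)}\le e^{-dt/T}$ for $0<t\le T$. By \eqref{sandwich},
\begin{equation}\label{smoothing}
\|f_b\|_p\le e^{-db/B}\qquad\text{for }\ 0<b\le B=\frac T{q-1}=(p-1)\,T.
\end{equation}
If $f$ is Lipschitz, insert this in \eqref{flow3} and let $b\to0$. We get
$2d/B\le(p-1)\|\nabla f\|_p^2$, which is \eqref{tail}.

To prove \eqref{jackson}, let $g$ be Lipschitz with $\int g\,d\mu=0$, and let
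$f$ be real-valued as above. Given $Y_b$, the law of $X$ is
$(1/b)$-log-concave, so its Cheeger constant is at least $c/\sqrt b$ (see
\cite{BaL}). The resulting Poincar\'e inequality in $L^q$, averaged over $Y_b$,
reads
\begin{equation}\label{approx}
\big(\E\,|g(X)-g_b(Y_b)|^q\big)^{1/q}\le C\sqrt b\ \|\nabla g\|_q.
\end{equation}
Put $b_j=\min(2^jB/d,\,B)$ for $0\le j\le J$, where $J$ is the first index with
$b_J=B$. Let $u_j=f_{b_j}(Y_{b_j})$ and $v_j=g_{b_j}(Y_{b_j})$, and set
$u_{-1}=f(X)$, $v_{-1}=g(X)$. By the reversed martingale property,
$$
\int fg\,d\mu=\sum_{j=0}^J\E\,u_{j-1}(v_{j-1}-v_j)+\E\,u_Jv_J.
$$
The difference $v_{j-1}-v_j$ is a conditional expectation of $g(X)-v_j$. By
\eqref{approx}, its $L^q$-norm is at most $C\sqrt{b_j}\,\|\nabla g\|_q$. Using
\eqref{smoothing}, and \eqref{cheeger} for the last term, we conclude that
\begin{align*}
\Big|\int fg\,d\mu\Big|
&\le C\Big[\sqrt{\frac Bd}\,\Big(1+\sum_{j\ge1}2^{j/2}e^{-2^{j-1}}\Big)
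+e^{-d}\sqrt{\frac d\kappa}\,\Big]\,\|\nabla g\|_q\\
&\le\frac{C}{\sqrt{(q-1)\,\kappa d}}\ \|\nabla g\|_q.
\end{align*}
Taking the supremum over $f$, as in \eqref{hb}, gives \eqref{jackson}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
Given $x_0$ and $m$, let $\delta^2=\|\,|x-x_0|^2-m\|_d$. Then \eqref{hyp} holds with
$$
\phi(x)=\frac d{\delta^2}\,\big(|x-x_0|^2-m\big),\qquad\kappa=\frac{2d}{\delta^2}.
$$
So \eqref{mrs} follows from \eqref{jackson}. The exponential bound follows from
\eqref{tail}, as in the proof of Corollary~\ref{conc}. For the uniform measure
on $K$, take $x_0\in K$ and $m=0$ to get \eqref{body}.
\end{proof}

\section{Examples}

We first show that Corollary~\ref{all} gives the exact order for all
log-concave weights on the line.

\begin{proposition}\label{line}
For every log-concave measure $\mu$ on $\R$ and every $d\ge1$, there is a
Lipschitz function $f\ne0$ with $f\perp\PP$ and
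$$
\|f\|_2\ge c\,\frac{\delta_d(\mu)}d\ \|f'\|_2.
$$
\end{proposition}

\begin{proof}
Take $V$ lower semicontinuous, and translate so that its minimum is at $0$. Let
$r$ be the supremum of $|x|$ on the interval $\{V\le V(0)+d\}$. After a
reflection, this interval contains $[0,r)$.

By convexity, $V(x)\le V(0)+dx/r$ on $[0,r)$, which implies
$e^{-V(0)}\le2d/r$. Also $V(x)\ge V(0)+d|x|/r$ for $|x|>r$. Integration gives
$\delta_d(\mu)\le(\E|X|^{2d})^{1/(2d)}\le Cr$.

On $[0,r/2]$ we have $0\le V'\le2d/r$. Divide this segment into $d+1$ equal
intervals. On each of them the density varies by a factor of at most $e$. The
tent functions on these intervals span a space of dimension $d+1$, on which
$\|f'\|_2\le C(d/r)\|f\|_2$. Since $\dim\PP=d$, this space contains a nonzero
$f\perp\PP$.
\end{proof}

For the density proportional to $e^{-|x|^\alpha}$ with fixed $\alpha\ge1$, this
recovers the classical rate $d^{1/\alpha-1}$. In the notation of weighted
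approximation theory, $\delta_d$ plays the role of the
Mhaskar--Rakhmanov--Saff number, cf.\ \cite{Lu}.

In high dimensions, the thin-shell form of $\delta_d$ can be much better than
the diameter. If $X$ is uniform in the Euclidean unit ball, then $1-|X|^2$ has
the beta distribution with parameters $1$ and $n/2$. Hence
$\delta_d^2\le Cd/(n+d)$. A $1$-Lipschitz function on the ball which is
orthogonal to $\PP$ thus satisfies
$$
\E\exp\big\{c\sqrt{d\,(n+d)}\ |f(X)|\big\}\le2.
$$

Finally, consider the $\beta$-ensembles from \cite[Section 1.3]{BGS}. Their
density on $\{\lambda_1<\dots<\lambda_N\}$ is proportional to
$$
\exp\Big\{-\frac{\beta N}2\sum_kW(\lambda_k)\Big\}\prod_{k<l}(\lambda_l-\lambda_k)^\beta.
$$
If $W''\ge\alpha>0$, this measure is $(\alpha\beta N/2)$-log-concave. By
Theorem~\ref{uniform}, every $1$-Lipschitz function of the ordered particles is
within $L^2$-distance $\sqrt{2/(\alpha\beta Nd)}$ of a polynomial of degree at
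most $d-1$ in $\lambda_1,\dots,\lambda_N$. If the function is orthogonal to all
such polynomials, Corollary~\ref{conc} shows that it has exponential tails on
this scale.

\end{document}
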